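\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\rd}{\operatorname{rd}}
\renewcommand{\phi}{\varphi}

\title{A polynomial-time approximation scheme for Asymmetric TSP on embedded graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time approximation scheme for the asymmetric traveling salesman problem on directed graphs of any fixed orientable or non-orientable genus, with arbitrary non-negative arc costs. The algorithm is deterministic and does not need an embedding as input.

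Erickson and Sidiropoulos showed that an $f(n)$-approximation for general graphs yields an $O(f(g))$-approximation for genus $g$. As far as we know, the best ratio available until now, even for planar digraphs, was the ratio of about $12.26$ that Hajiaghayi and Yun recently obtained for general digraphs. Our result replaces it by $1+\eps$ on every fixed surface.
\end{abstract}

\section{Introduction}

In the Asymmetric Traveling Salesman Problem (ATSP) we are given a strongly connected digraph $G=(V,E)$ with non-negative rational arc costs $c$, and we seek a cheapest closed walk that visits every vertex. We write $\OPT$ for its cost.

Asadpour et al.~\cite{AGMOS} used thin trees to approximate ATSP within $O(\log n/\log\log n)$. With the same tool, Oveis Gharan and Saberi~\cite{OS} obtained a constant factor for planar graphs and $O(\sqrt g\log g)$ for orientable genus $g$. Erickson and Sidiropoulos~\cite{ES} then reduced genus $g$, orientable or not, to general instances with $O(g)$ vertices, losing a constant factor. These bounds were later overtaken by results for general digraphs. Svensson, Tarnawski, and V\'egh~\cite{STV} gave a constant-factor approximation. The constant was lowered to $22+\eps$ by Traub and Vygen~\cite{TV}, below $15$ by Vygen~\cite{Vyg}, and to about $12.26$ by Hajiaghayi and Yun~\cite{HY}. The recently announced construction of strong thin trees~\cite{OAI} gives another route to a constant factor. We know of no better ratio for weighted planar digraphs.

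The symmetric problem, in contrast, has long had approximation schemes on planar graphs~\cite{AGKKW,Klein} and on graphs of bounded genus~\cite{DHM}. We show that symmetry is not needed.

\begin{theorem}\label{thm:main}
For every fixed $g\ge 0$ and $\eps>0$, there is a deterministic polynomial-time $(1+\eps)$-approximation algorithm for ATSP on digraphs of orientable or non-orientable genus at most $g$. No embedding has to be supplied. For planar inputs of size $n$, the running time is $n^{\mathrm{poly}(1/\eps)}$.
\end{theorem}

Unless $\mathrm P=\mathrm{NP}$, there is neither an exact polynomial-time algorithm nor a fully polynomial scheme, because Hamiltonicity is NP-complete in planar graphs~\cite{GJT}. The running time cannot be polynomial in $g$ either, because general ATSP is APX-hard~\cite{KLS}. The exponent of our running time depends on both $g$ and $\eps$, so we obtain no improvement when $g$ is part of the input. We do not know whether this dependence can be moved out of the exponent.

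\subsection{A high-level description of the algorithm}

\paragraph{Rounding or cutting.}
The schemes for the symmetric problem start from a light spanner, for which we have no directed substitute. We use a fractional solution $x$ in its place. Since the Held-Karp LP has integrality gap at least $2$ in general~\cite{CGK}, we follow the round-or-cut method of Carr et al.~\cite{CFLP}. We either round $x$ at a loss of $1+O(\eps)$, or find an inequality that separates $x$ from all tours.

\paragraph{Local tours.}
We view $x$ as a length function on the dual graph. As in~\cite{OS,ES}, the cut constraints say that the dual has no short contractible cycle. On a planar part of the surface, a circulation is the gradient of a potential on the faces, an idea that goes back at least to Hassin~\cite{Has}. By rounding suitable potentials, we find a cheap integer circulation $Z$ that cuts the dual into \emph{cells} of bounded diameter. It plays the role of Klein's contraction decomposition~\cite{Klein}. In each cell, a dynamic program either separates $x$, or writes $(1+O(\eps))x$ as an average of local tours.

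\paragraph{How can local tours be glued?}
Tours sampled in adjacent cells do not conserve flow where they meet, and routing the imbalance along $Z$ is too expensive. We therefore splice many samples together along level sets of the differences of their potentials, until the potential is everywhere close to that of $x$. This imitates the laminates of the calculus of variations~\cite{Dac}. Splicing can disconnect the tour, and in a digraph even one missed vertex may be very expensive to pick up. Our main structural lemma uses Euler's formula to show that the repairs are cheap on average.

\paragraph{Short handles.}
All of this requires that the dual has no short non-contractible cycle. If there is one, then either we can cut off $x$, or an optimal tour crosses the cycle only a few times. In the second case we reduce to smaller genus, adapting a recent reduction of Li~\cite{Li}.

\subsection{Preliminaries}

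Our terminology for surfaces follows~\cite{MT}. From now on $g$ is the Euler genus, and $n$ is the size of the input. We assume that $\eps$ is small and that $1/\eps$ is an integer. \emph{Constants hidden by $O(\cdot)$ depend only on $g$.} For fixed $g$, a cellular embedding of minimum Euler genus can be computed in linear time~\cite{Moh}, so we assume that $G$ comes with one.

We speak of \emph{vertices} and \emph{arcs} in $G$, and of \emph{nodes} and \emph{edges} in the dual $G^*$. Nodes are identified with faces of $G$, and edges with arcs. Paths and cycles in the dual are simple, and they ignore directions unless we call them directed. The edges of a contractible dual cycle form a cut of $G$, and every cut of $G$ contains a dual cycle.

A \emph{circulation} is a real vector $y$ on the arcs, possibly with negative entries, that satisfies flow conservation. We write $c(y)=c\cdot y$, and $y(X)=\sum_{e\in X}y(e)$ for a set $X$ of arcs. A \emph{tour} is a non-negative integer circulation whose support is connected and spanning. In particular, a non-negative integer circulation is a tour if it vanishes on no dual cycle.

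Suppose that each face $a$ has been given an orientation, and let $\partial a$ be the unit circulation around its boundary. For a function $\phi$ on the nodes, let $\partial\phi=\sum_a\phi(a)\,\partial a$ and $\|\phi\|=\max_a|\phi(a)|$. On an arc between faces $a$ and $b$, the value of $\partial\phi$ is $\pm\phi(a)\pm\phi(b)$. Reversing the orientation of $a$ and negating $\phi(a)$ leaves $\partial\phi$ unchanged.

We use two known properties of embedded graphs.

\begin{theorem}[Klein, Plotkin, and Rao \cite{KPR}; see \cite{FT,Fil}]\label{thm:kpr}
There is an integer $\kappa=O(1)$ with the following property. Given $r>0$ and a graph of Euler genus at most $g$ with non-negative edge lengths, we can compute in polynomial time $\kappa$ partitions of its nodes such that (i) any two nodes in a common part are at distance at most $\kappa r$, and (ii) for every node, some part of some partition contains all nodes within distance $r$ of it.
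\end{theorem}

\begin{theorem}[Van den Heuvel et al.~\cite{HOQRS}]\label{thm:wcol}
Let $s\ge1$. The nodes of a graph of Euler genus $O(1)$ can be ordered so that $|W(z)|=O(s^3)$ for every node $z$. Here $W(z)$ is the set of nodes $v$ such that $v$ is the smallest node on some path from $z$ to $v$ with at most $s$ edges.
\end{theorem}

Every random choice below has polynomially many distinct outcomes, with computable probabilities. Expectations can therefore be evaluated exactly.

\subsection{Organization}

Section~\ref{sec:LP} sets up the relaxation and states the rounding theorem. Section~\ref{sec:cells} constructs the cells, and Section~\ref{sec:local} computes the local tours. Section~\ref{sec:links} bounds the cost of repairs, which Section~\ref{sec:glue} uses to prove the rounding theorem. Section~\ref{sec:handles} deals with short non-contractible cycles. Section~\ref{sec:algorithm} proves Theorem~\ref{thm:main}.

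\section{The Held-Karp LP relaxation}\label{sec:LP}

The Held-Karp LP minimizes $c(x)$ over the non-negative circulations $x$ with $x(\delta(U))\ge2$ for all $\emptyset\ne U\subsetneq V$. Here $\delta(U)$ is the set of arcs that enter or leave $U$. Given a feasible $x$, we assign length $x(e)$ to each dual edge $e$. Every contractible dual cycle then has length at least $2$.

We fix the parameters
\[
m=\eps^{-8},\qquad M=m^{10},\qquad K=M/\eps^2,\qquad R=3\kappa K,
\]
and an integer $L\ge4R$ that is large enough for Lemma~\ref{lem:homology}. We call $x$ \emph{wide} if it is feasible and every non-contractible dual cycle has length greater than $L$. In a planar graph, every feasible $x$ is wide.

\begin{theorem}[Rounding]\label{thm:round}
Given a wide $x$, we can find in polynomial time either a tour of cost at most $(1+O(\eps))c(x)$, or an inequality $q\cdot y\ge q_0$ with $q\ge0$ that holds for all tours $y$ and fails for $x$.
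\end{theorem}

We fix a wide $x$ until the end of Section~\ref{sec:glue}.

The \emph{ball} $D$ with center $o$ consists of the nodes within distance $R$ of $o$, and the edges of length at most $2R$ between them. Its fundamental cycles with respect to a shortest-path tree have length at most $4R$, so every closed walk in $D$ is contractible. Hence $D$ lifts to the universal cover of the surface, and we regard it as a plane graph. An orientation of the cover orients the faces of $G$ that are nodes of $D$. It also directs each edge $e$ of $D$, from the face $e^-$ on the right of the arc to the face $e^+$ on its left.

\begin{definition}[Proper potentials]
A \emph{potential} is a real function $\phi$ on the nodes, and its gradient is $\nabla\phi(e)=\phi(e^+)-\phi(e^-)$. It is \emph{monotone} if $\nabla\phi\ge0$. An edge or a cycle is \emph{flat} if $\phi$ is constant on it. A potential is \emph{proper} if it is integer-valued and monotone, and has no flat cycle.
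\end{definition}

On the edges of $D$ we have $\partial\phi=\nabla\phi$. Since the cycles of $D$ are cuts of $G$, every circulation restricts to a gradient on $D$, and every tour restricts to the gradient of a proper potential. We write $\pi$ for the potential with $\nabla\pi=x$ and $\pi(o)=0$. Note that $\|\pi\|\le R$.

We will often replace a monotone potential $\phi$ by $\lfloor\phi+\theta\rfloor$, with a single $\theta$ uniform in $[0,1)$. The result is monotone and has expectation $\phi$.

\section{Cell decompositions}\label{sec:cells}

In the plane, every circulation has the form $\partial\psi$. Our first lemma is the substitute for this fact on other surfaces.

\begin{lemma}\label{lem:homology}
For any circulation $y$, we can find in polynomial time a circulation $\omega$ with $|\omega|\le x/K$, an integer circulation $N$, and a function $\psi$, such that $y+\omega=2N+\partial\psi$.
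\end{lemma}

\begin{proof}
The space of circulations modulo the span of the $\partial a$ has dimension at most $g$, and the integer circulations project to a lattice in it. Let $\mathcal K$ be the projection of the set of circulations $\omega'$ with $|\omega'|\le x/2K$. We need a lattice point in $y/2+\mathcal K$.

A non-zero vector of the dual lattice is represented by an integer vector $\eta$ on the arcs that is orthogonal to every $\partial a$, but not to every circulation. By minimum-cost flow duality, the width of $\mathcal K$ in this direction is $\sum_e x(e)|\eta(e)|/K$ for some such representative $\eta$.

We claim that the support of $\eta$ contains a non-contractible cycle. While the support contains a contractible cycle, we shrink it by subtracting a multiple of the signed incidence vector of the corresponding cut. This changes no inner product with a circulation. The final vector is thus non-zero and orthogonal to every $\partial a$. Its support has no node of degree one, so it contains a cycle, which must be non-contractible.

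Hence $\mathcal K$ has lattice width greater than $L/K$. By the flatness theorem (see~\cite{KL}), a convex body contains a lattice point once its lattice width exceeds a constant depending only on the dimension. We choose $L$ accordingly. The point can be found by mixed integer programming with at most $g$ integer variables~\cite{Len}.
\end{proof}

\begin{lemma}[Computing the cells]\label{lem:cells}
We can compute in polynomial time a non-negative integer circulation $Z$ with $c(Z)=O(c(x)/K)$, such that every component of $G^*-\operatorname{supp}Z$ is a subgraph of a ball.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:homology} applied to $3x/K$, there is a circulation $2N+\partial\psi$ between $2x/K$ and $4x/K$. Apply Theorem~\ref{thm:kpr} to $G^*$ with $r=3K$, and consider one of the partitions. Each part $C$ lies in a ball. Orient its faces as in that ball, changing signs in $\psi$ accordingly, and for $a\in C$ let
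\[
b(a)=\min\{3K,\ \dist(a,G^*\setminus C)\}.
\]
Then $|\partial b(e)|\le2x(e)$ for every edge $e$. Indeed, if $e$ joins different parts, then $b\le x(e)$ at both ends. If $e$ lies within a part, then either it belongs to the ball and $|\nabla b(e)|\le x(e)$, or $x(e)>2R\ge2\|b\|$. So both circulations $2N+\partial(\psi\pm b/K)$ are non-negative.

For $\theta$ uniform in $[0,1)$, let $\rd(t)=\lfloor\theta+t/2\rfloor-\lfloor\theta-t/2\rfloor$. This function is odd and non-decreasing, and satisfies $\rd(t+2)=\rd(t)+2$, $|\rd(t)-t|<1$, and $\E\rd(t)=t$. Define
\[
Z^\pm=2N+\partial\rd(\psi\pm b/K).
\]
For an integer $j$, the inequality $2j+u+v\ge0$ implies $2j+\rd(u)+\rd(v)=\rd(2j+u)-\rd(-v)\ge0$. Hence $Z^\pm\ge0$. Let $Z$ be the sum of $Z^++Z^-$ over the $\kappa$ partitions. Then $\E Z\le8\kappa x/K$, and we take the cheapest outcome.

An edge with $Z(e)=0$ has $x(e)<K$, because rounding changes each value by less than $2$. Given a node $a$, choose a partition in which $b(a)=3K$. Follow a path from $a$ on which $Z$ vanishes. While the path stays in the part of $a$, the function $\rd(\psi+b/K)-\rd(\psi-b/K)$ is constant along it, since its gradient is $Z^+-Z^-$. This function differs from $2b/K$ by less than $2$, so $b$ remains greater than $K$. The next edge therefore cannot leave the part. Thus the component of $a$ lies in one part and has only edges shorter than $K$.
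\end{proof}

We call these components \emph{cells}, and their edges \emph{inner} edges.

\section{Computing local tours}\label{sec:local}

In this section we work in one ball $D$ with center $o$. We will either separate $x$, or express a multiple of $\pi$ as an average of bounded proper potentials. We begin with a proper potential that is expensive but well behaved.

\begin{lemma}\label{lem:reference}
We can construct a random proper potential $\sigma$ on $D$ with the following properties.
\begin{description}
\item{(1)} For a fixed $\beta=O(1/\eps)$, we have $\E\sigma=\beta\pi$, and always $\|\sigma-\beta\pi\|=O(1)$.
\item{(2)} If a cycle is the union of two paths from $u$ to $v$ along which $\sigma$ never decreases, then $\pi(v)-\pi(u)\ge1-\eps$.
\end{description}
\end{lemma}

\begin{proof}
In this proof distances are measured in $D$. Let $r=1/(16\kappa)$ and $\delta=\eps r/8$. Apply Theorem~\ref{thm:kpr} to $D$ with radius $4r$, so that parts have diameter at most $1/4$. Pick a node $o_C$ in each part $C$. For each partition and each $i\in\{0,\dots,4\kappa\}$, define
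\[
b(a)=\min\bigl\{\dist(a,D\setminus C),\ \max\{0,\dist(o_C,a)-ir\}\bigr\}\qquad(a\in C).
\]
These $O(1)$ functions satisfy $|\nabla b|\le x$. For every node $a$, one of them equals $\dist(o_C,\cdot)-ir$ on all nodes within distance $r$ of $a$. To see this, take a part $C$ containing all nodes within distance $4r$ of $a$, and $i=\max\{0,\lfloor\dist(o_C,a)/r\rfloor-1\}$. Let
\[
\sigma=\sum_b\Bigl(\bigl\lfloor(\pi+b)/\delta+\theta\bigr\rfloor+\bigl\lfloor(\pi-b)/\delta+\theta\bigr\rfloor\Bigr).
\]
Every term is monotone, (1) holds, and every flat edge has length less than $\delta$.

The \emph{descent} of a path is the total length of the edges that it traverses backwards. If $\sigma$ never decreases along the path, these edges are flat for every term of $\sigma$. Consider such a path of length at most $r$, and choose $b$ and $C$ as above for its first node. All its edges belong to the shortest-path tree of $o_C$, since otherwise there would be a cycle of length at most $1/2+r$. So the path first moves towards $o_C$ in this tree, and then away from it. On the second portion, $\pi-b$ is constant on forward edges and drops by $2x(e)$ on each backward edge $e$. Its rounding is constant on the whole portion, so the descent there is less than $\delta/2$. The same holds on the first portion, using $\pi+b$.

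Now take a path or cycle of length $\Lambda\ge1$ along which $\sigma$ never decreases. Split it greedily into at most $\Lambda/r+1$ pieces, each consisting of a path of length at most $r$ and at most one more edge. Its descent is at most $2\delta(\Lambda/r+1)\le\eps\Lambda/2$, so $\pi$ increases along it by at least $(1-\eps)\Lambda$. Since cycles have length at least $2$, there is no flat cycle. Applying the bound to the longer of the two paths gives (2).
\end{proof}

Fix an integer $B_0=\Theta(R/\eps)$ such that always $\|\sigma\|\le B_0$. We use $\sigma$ to replace the very high and very low parts of a potential.

\begin{lemma}[Truncation]\label{lem:truncate}
There are an integer $B_1=\Theta(R/\eps^2)$ and an explicit non-negative matrix $\mathsf T$, with $\mathsf Tx\le(1+O(\eps))x$, such that every proper potential $\phi$ can be turned into a random proper potential $\hat\phi$ with $\|\hat\phi\|\le B_1$ and $\E\nabla\hat\phi\le\mathsf T\nabla\phi$.
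\end{lemma}

\begin{proof}
Shift $\phi$ so that $\phi(o)=0$. Let $T=B_0/\eps$, and choose $t$ uniformly from $\{T+1,\dots,2T\}$, independently of $\sigma$. Set $\hat\phi=\phi$ where $|\phi|\le t$, and $\hat\phi=\sigma\pm(t+B_0+1)$ where $\pm\phi>t$. Edges between different regions have positive gradient, and no region contains a flat cycle. So $\hat\phi$ is proper, and $\|\hat\phi\|\le B_1:=2T+2B_0+1$.

If $\phi$ crosses one of the thresholds $\pm(t+\frac12)$ along $e$, then $\nabla\hat\phi(e)$ exceeds $\nabla\phi(e)$ by at most $2B_0$ per threshold crossed. The expected number of thresholds crossed is at most $\nabla\phi(e)/T$. If both ends of $e$ are high, or both are low, then $\nabla\hat\phi(e)=\nabla\sigma(e)$. This requires $\nabla\phi(P_e)>T$, where $P_e$ is a fixed shortest path from $o$ to $e^-$. Therefore
\[
\E\nabla\hat\phi(e)\le(1+2\eps)\nabla\phi(e)+\frac{\beta x(e)}{T}\,\nabla\phi(P_e).
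\]
The right side defines $\mathsf T$. Finally, $x(P_e)\le R$ and $\beta R/T=O(\eps)$.
\end{proof}

For non-negative edge costs $p$, write $p(\phi)=p\cdot\nabla\phi$. The next lemma optimizes over solutions of small width without knowing their decomposition. As in~\cite{Li}, a known tour is used to list the candidate sets.

\begin{lemma}\label{lem:dp}
Let $D'$ be a connected plane digraph with costs $p\ge0$, a node $o$, and a proper potential $\sigma$. Call a proper potential $\phi$ \emph{$W$-shallow} if every node is joined to $o$ by a path on which at most $W$ edges have $\nabla(\sigma+\phi)>0$. In time $n^{O(W)}$ we can compute a proper potential that costs no more than any $W$-shallow one.
\end{lemma}

\begin{proof}
The gradients of proper potentials are exactly the tours of the planar dual of $D'$. In that graph, replace each vertex by a directed cycle of cost zero, with one vertex for each incident arc end. Every tour extends to a tour that uses all new arcs, and every tour of the new graph contracts to a tour of the old one. Let $S$ consist of the new arcs and the support of $\nabla\sigma$. Since $S$ is connected and spanning, we can list the $n^{O(W)}$ vertex sets $U$ with $|S\cap\delta(U)|\le2W+3$.

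A \emph{state} consists of such a set $U$, at most $2W+3$ arcs of $\delta(U)$ with positive multiplicities $O(n)$, and a partition of these arcs. A solution for the state is a multiset of arcs inside $U$ that, together with the chosen arcs, balances every vertex of $U$. It must also connect every vertex of $U$ to a chosen arc, and connect the chosen arcs inside $U$ according to the partition. For the full vertex set, a solution is a tour. We process states by increasing $|U|$, starting from singletons. For each state we keep the cheapest solution obtained by combining those of two or three compatible states whose sets partition $U$. We return the tour found, or $\sigma$ if none is found.

Let $\phi$ be $W$-shallow, and let $H=S\cup\operatorname{supp}\nabla\phi$. This plane graph has maximum degree $3$, and its dual has a breadth-first tree of depth at most $W+1$. The arcs not used by that tree form a spanning tree of $H$, which we root at a leaf. If $U$ is the vertex set of a proper rooted subtree, then $H\cap\delta(U)$ is a fundamental cycle of the dual tree, and has at most $2W+3$ arcs. Each rooted subtree consists of one vertex and at most two smaller subtrees. A cheapest tour supported in $H$ has multiplicities $O(n)$, so it induces a state on each of these sets. By induction, the program finds a tour that is no more expensive.
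\end{proof}

An arbitrary proper potential need not be shallow. We show that it can be made shallow at a penalty that is linear in its gradient, and that the penalty is small at $x$.

\begin{lemma}\label{lem:oracle}
Given costs $p\ge0$ on the edges of $D$, we can compute in polynomial time a proper potential $\phi$ and a vector $q\ge0$, such that $q\cdot x\le(1+O(\eps))\,p\cdot x$ and
\[
p(\phi)\le q\cdot\nabla\phi^*+O(\eps)\,p\cdot x\qquad\text{for every proper potential }\phi^*.
\]
\end{lemma}

\begin{proof}
We use the following construction twice. For a monotone potential $\zeta$, let $\rho(a)$ be the minimum, over paths from $o$ to $a$, of the sum of $\nabla\zeta$ over the forward edges. Then $0\le\nabla\rho\le\nabla\zeta$. The \emph{deep set of $\zeta$ at scale $T$} is $\Delta=\{a:\rho(a)>t\}$, with $t$ uniform in $[T,2T]$. It has three properties.
\begin{itemize}
\item No edge leaves $\Delta$, and an edge $e$ enters $\Delta$ with probability at most $\nabla\zeta(e)/T$.
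\item Every path $P$ from $o$ to $\Delta$ has $\nabla\zeta(P)>T$.
\item Every node outside $\Delta$ is joined to $o$ by a path $P$ outside $\Delta$ with $\nabla\zeta(P)\le4T+2\|\zeta\|$.
\end{itemize}

\emph{The computation.} Take independent samples $\sigma,\sigma'$ from Lemma~\ref{lem:reference}. Let $\Delta_1$ be the deep set of $\pi+\sigma$ at scale $T_1=B_1/\eps^2$, and let $p_1$ be the total cost of the edges entering it. Then $\E[B_1p_1]=O(\eps)\,p\cdot x$. By Markov's inequality along a shortest path, each node lies in $\Delta_1$ with probability at most $(1+\beta)R/T_1=O(\eps^3)$. Let $\phi_0$ be $\sigma'+B_0+1$ on $\Delta_1$, and $0$ elsewhere. This potential is monotone, and since $\sigma'$ is independent of $\Delta_1$,
\[
\E\,p(\phi_0)=O(\eps)\,p\cdot x.
\]

Obtain $D'$ from $D$ by contracting each component of $D[\Delta_1]$ to a new node, discarding the edges inside it. Any proper potential on $D$ of norm at most $B_1$ \emph{induces} a proper potential on $D'$, by giving the new nodes the value $B_1+1$. This adds $O(B_1p_1)$ to its cost. Let $\sigma_1$ be induced by $\sigma$, so that $\E\,p(\sigma_1)=O(1/\eps)\,p\cdot x$. Conversely, a proper potential on $D'$, viewed as a potential on $D$, becomes proper when we add $\phi_0$.

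We apply Lemma~\ref{lem:dp} to $D'$ and $\sigma_1$, with a bound $W=O(T_1/\eps^2)$ determined below, and add $\phi_0$ to the result. Let $\phi$ be the cheapest potential obtained over all outcomes of $\sigma$, $\sigma'$, and $\Delta_1$.

\emph{The comparison.} Every node $a\notin\Delta_1$ is joined to $o$ by a path $P_a$ outside $\Delta_1$ with $x(P_a)+\nabla\sigma(P_a)\le5T_1$. Given $\phi^*$, let $\hat\phi$ be its truncation, drawn independently of everything so far, and let $\phi_1$ be induced by $\hat\phi$. In $D'$, let $\Delta_2$ be the deep set of $\sigma_1+\phi_1$ at scale $T_2=T_1/\eps^2$. Let $\phi_2$ be $\sigma_1+2B_1+2$ on $\Delta_2$, and $\phi_1$ elsewhere. This potential is proper.

It is also shallow. For $a\notin\Delta_1$, let $a'$ be the last node of $P_a$ outside $\Delta_2$. Some path from $o$ to $a'$ outside $\Delta_2$ has $O(T_2)$ edges with $\nabla(\sigma_1+\phi_2)>0$. The rest of $P_a$ has at most $5T_1+1$ such edges, since $\nabla\phi_2=\nabla\sigma_1$ inside $\Delta_2$. A new node needs one more edge. So $W=O(T_2)$ suffices, and $p(\phi)\le p(\phi_0)+p(\phi_2)$ for every outcome.

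For an edge $e$ of $D'$, the tail $e^-$ is never a new node. If $e^-\in\Delta_2$, then $\nabla\hat\phi(P_{e^-})>T_2-5T_1\ge T_2/2$. Averaging over $\Delta_2$ alone, we get
\[
\E\,p(\phi_2)\le p(\phi_1)+O\Bigl(\frac{B_1}{T_2}\Bigr)\bigl(p(\sigma_1)+p(\phi_1)\bigr)+\frac2{T_2}\sum_e p(e)\,\nabla\sigma_1(e)\,\nabla\hat\phi(P_{e^-}).
\]
Now substitute $p(\phi_1)\le p(\hat\phi)+O(B_1p_1)$ and $\E\nabla\hat\phi\le\mathsf T\nabla\phi^*$, and average over the remaining choices. This bounds $p(\phi)$ by an explicit affine function of $\nabla\phi^*$, whose constant term is $O(\eps)\,p\cdot x$. Its linear part $q$ is non-negative, and
\[
q\cdot x\le(1+O(\eps))\,p\cdot x+O(T_1/T_2)\,\E\,p(\sigma_1)=(1+O(\eps))\,p\cdot x.\qedhere
\]
\end{proof}

\begin{lemma}[Computing local tours]\label{lem:local}
There are numbers $\lambda=1+O(\eps)$ and $B=\Theta(K/\eps^2)$, the same for all balls, with $\lambda(1-\eps)\ge1$ and the following property. In polynomial time we can find either an inequality as in Theorem~\ref{thm:round}, or a random proper potential $\phi$ on $D$ with $\|\phi\|\le B$ and $\E\phi=\lambda\pi$.
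\end{lemma}

\begin{proof}
Let $\lambda_1=1+C\eps$ for a sufficiently large constant $C$. Suppose that a call to Lemma~\ref{lem:oracle} returns $\phi$ with $p(\phi)>\lambda_1\,p\cdot x$. Then the inequality $q\cdot y\ge p(\phi)-O(\eps)\,p\cdot x$ from that lemma holds for all tours $y$ and fails for $x$, and we stop.

Otherwise we argue as Carr and Vempala~\cite{CV} do. Run the ellipsoid method on the system
\[
p\ge0,\qquad(\lambda_1+\eps)\,p\cdot x\le1,\qquad p(\phi)\ge1\ \text{ for all proper }\phi.
\]
Lemma~\ref{lem:oracle} supplies a violated constraint, with polynomially bounded coefficients, whenever the first two conditions hold. So we obtain polynomially many potentials that already make the system infeasible. By LP duality, some distribution on them has $\E\nabla\phi\le(\lambda_1+\eps)x$.

After truncation, $\E\nabla\hat\phi\le\lambda x$ for a suitable $\lambda$. The potential $\xi=\lambda\pi-\E\hat\phi$ is then monotone. Hence $\hat\phi+\lfloor\xi+\theta\rfloor$ is proper, has expectation $\lambda\pi$, and has norm at most $B:=2B_1+\lambda R+1$.
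\end{proof}

\section{The price of reconnecting}\label{sec:links}

For each cell we fix a ball containing it. This orients every face and directs every inner edge.

The \emph{price} $\ell(e)$ of an arc is the cost of a cheapest closed walk through $e$. Paying $\ell(e)$ lets us add $e$ to the support of any circulation. A single price can be as large as $\OPT$. The next lemma shows that certain families of cuts can nevertheless all be crossed at a small total price.

A digraph is \emph{diamond-free} if it has no two distinct directed paths with the same first node and the same last node. An induced subgraph is \emph{convex} if it contains every directed path between two of its nodes.

\begin{lemma}[Reconnecting]\label{lem:links}
Let $Y$ be a non-negative integer circulation whose support contains that of $Z$. Let the edges with $Y(e)=0$ be partitioned into a set $A$, a forest $F$, and a set $S$. Let $H$ be the digraph with edge set $S$ obtained by contracting $F$, and suppose that its directed walks have at most $s\ge1$ edges. If $Q$ is a convex diamond-free subgraph of $H$, then some set of edges of total price
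\[
O(s^6)\cdot\bigl(c(Y)+c(S)+\ell(A)\bigr)
\]
meets every cycle of $Q$.
\end{lemma}

\begin{proof}
The hypotheses are unaffected by reversing all edges of a cell. So if the surface is orientable, we may orient all faces consistently, which directs all dual edges. If it is not, we work in the orientable double cover, and project to $G$ the circulations and the edge set that we construct. This at most doubles the genus and the costs.

\emph{Cutting along $Y$.} Replace each arc $e$ by $Y(e)$ parallel strands. At each vertex, join incoming to outgoing strands without crossings, by repeatedly matching two neighboring strands of opposite kinds. This turns $Y$ into disjoint simple closed curves. Cut the surface along them, and collapse each boundary circle to a new node. We obtain a union of closed surfaces whose total genus is no larger than before.

Extend $H$ to a digraph $H^+$ on these surfaces, by adding the new nodes and the first and last segment of each edge that was cut. The right side of each curve becomes a sink, and the left side a source. So directed walks in $H^+$ have at most $s+2$ edges.

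We define weights $w$ on the nodes of $H^+$. A new node weighs the cost of its curve. Each edge $e$ of $S\cup\operatorname{supp}Y$ contributes $c(e)$ to both of its original ends, and each edge of $A$ contributes $\ell(e)$ to both of its ends. The total weight is $O(c(Y)+c(S)+\ell(A))$.

\emph{Bounding one price.} Let $e\in S$. We claim that $\ell(e)$ is at most the total weight of the nodes reachable from $e^+$ in $H^+$. Let $U$ be the set of faces of $G$ represented by these nodes. To the circulation $\partial\mathbf 1_U$, add every curve whose sink is reachable. The result is $1$ on $e$, since $H$ is acyclic. It is zero on $F$ and non-negative on $S$. It is also non-negative on $\operatorname{supp}Y$, because an edge of $\operatorname{supp}Y$ that leaves $U$ is crossed by one of the added curves. For each edge of $A$ on which it is $-1$, add a cheapest closed walk of $G$ through that arc. We get a non-negative integer circulation that uses $e$ and costs at most the weight in question. In the same way, $\ell(e)$ is at most the total weight of the nodes that can reach $e^-$.

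We now replace these sums by maxima. Apply Theorem~\ref{thm:wcol} to $H^+$ with parameter $s+2$. Let $\tau=O(s^3)$ bound all $|W(z)|$, and put
\[
w^*(v)=\sum_{z:\,v\in W(z)}w(z),\qquad\text{so that}\qquad\sum_vw^*(v)\le\tau\sum_zw(z).
\]
The smallest node on a directed path from $e^+$ to $z$ lies in $W(e^+)\cap W(z)$. So the weight reachable from $e^+$ is at most the sum of $w^*$ over the reachable nodes of $W(e^+)$, and similarly for $e^-$.

For $t>0$, call $v$ \emph{heavy} if $w^*(v)>t$, and let $n_t$ be the number of heavy nodes. Let $H_t$ be the union of all non-trivial directed paths of $H^+$ between heavy nodes, and let $Q_t=Q\cap H_t$. We have shown that every edge of $Q$ with price greater than $\tau t$ belongs to $Q_t$.

\emph{Counting cycles.} We claim that the cycle space of $Q_t$ has dimension $O(n_t)$. It suffices to consider one surface $\Sigma$ on which $Q_t$ has a cycle. Suppose that $\Sigma$ contains $n'$ heavy nodes, and note that $n'\ge1$.

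Call a corner of $H_t$ \emph{straight} if one of its two edges enters the node and the other leaves it, and \emph{bent} otherwise. There are twice as many corners as edges, so Euler's formula for $H_t$ on $\Sigma$ reads
\[
\chi(\Sigma)=\sum_{v}\Bigl(1-\frac{\mathrm{straight}(v)}2\Bigr)+\sum_{f}\Bigl(\chi(f)-\frac{\mathrm{bent}(f)}2\Bigr),
\]
where the faces $f$ need not be disks. A node of $H_t$ that is not heavy has both an incoming and an outgoing edge, so the first sum is at most $n'$. Since $H_t$ is acyclic, every boundary walk has a positive even number of bent corners. Hence each term of the second sum is a non-positive integer, and at most $n'-\chi(\Sigma)$ of these terms are negative. A face whose term is zero is a disk bounded by two directed paths with the same ends.

At most $n'$ faces of $Q_t$ have a heavy node in their interior. Let $f$ be any other face of $Q_t$. An edge of $H_t$ inside $f$ would lie on a directed path between heavy nodes, and this path would meet $Q$ both before and after the edge. That contradicts convexity, so $f$ is also a face of $H_t$. Its term is negative. For otherwise its two bounding paths would coincide, as $Q$ is diamond-free, and then $\Sigma$ would be a sphere on which $Q_t$ is a single path. Thus $Q_t$ has at most $2n'-\chi(\Sigma)$ faces on $\Sigma$. The dimension of its cycle space is at most the number of faces plus the Euler genus, which is $O(n')$. This proves the claim.

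Finally, take the edges of $Q$ outside a spanning forest of maximum price. They meet every cycle. The number of them with price greater than $\tau t$ is at most the dimension of the cycle space of $Q_t$. So their total price is at most
\[
\tau\int_0^\infty O(n_t)\,dt=O(\tau)\sum_vw^*(v)=O(\tau^2)\sum_zw(z).\qedhere
\]
\end{proof}

\section{From local tours to a tour}\label{sec:glue}

From now on potentials are defined on all nodes, and gradients are taken on inner edges only. We let $\pi$ agree on each cell with the potential of $x$ in the chosen ball.

\begin{definition}[Patched potentials]
A \emph{patched potential} is a pair $\Phi=(\phi,A)$, where $\phi$ is a monotone integer potential, and $A$ is a set of inner edges that meets every flat cycle of inner edges. Its cost is $\cost(\Phi)=c\cdot\nabla\phi+\ell(A)$.
\end{definition}

We describe how to splice two patched potentials $\Phi_1,\Phi_2$ with $\|\phi_1\|,\|\phi_2\|\le2B$. Let $h:\mathbb Z\to\mathbb Z$ have slopes in $\{0,1\}$, and suppose that the points where its slope changes are at least $2m$ apart. Put
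\[
\psi=\phi_1-\phi_2,\qquad\eta=\lfloor\phi_1/m+\theta\rfloor+\lfloor\phi_2/m+\theta\rfloor,\qquad\phi=\phi_2+h(\psi)+\eta.
\]
The gradient of $\phi_2+h(\psi)$ lies between $\nabla\phi_1$ and $\nabla\phi_2$, so $\phi$ is monotone. Also,
\begin{equation}\label{eq:eta}
\E\nabla\eta=(\nabla\phi_1+\nabla\phi_2)/m\qquad\text{and}\qquad\|\eta\|=O(B/m)=O(\eps^2K).
\end{equation}
An inner edge $e$ has \emph{type 1} if $h$ has slope $1$ throughout $[\psi(e^-)-2m,\psi(e^-)+2m]$, and \emph{type 2} if $h$ has slope $0$ throughout this interval. Otherwise it is \emph{critical}.

\begin{lemma}[Splicing]\label{lem:splice}
There is a set $A^*$ of inner edges, which does not depend on $h$, with
\[
\ell(A^*)=O(m^8)\cdot\bigl(\cost(\Phi_1)+\cost(\Phi_2)+c(x)/\eps^2\bigr)
\]
and the following property. If $A$ consists of the type 1 edges of $A_1$, the type 2 edges of $A_2$, and the critical edges of $A_1\cup A_2\cup A^*$, then $(\phi,A)$ is a patched potential.
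\end{lemma}

\begin{proof}
Let $Y=\partial\eta+(2\|\eta\|+1)Z$. It equals $\nabla\eta\le\nabla\phi_1+\nabla\phi_2$ on inner edges, and it is positive on the other edges, where it costs $O(B)\,c(Z)=O(c(x)/\eps^2)$. Among the edges with $Y(e)=0$, set aside those of $A_1\cup A_2$. Let $F$ consist of the remaining edges that are flat for both $\phi_1$ and $\phi_2$, and let $S$ be the rest. Then $F$ is a forest and $c(S)\le\cost(\Phi_1)+\cost(\Phi_2)$. Define $H$ as in Lemma~\ref{lem:links}.

The two floors in $\eta$ divide $\mathbb Z^2$ into boxes of size $m\times m$. On each component of $H$, the pair $(\phi_1,\phi_2)$ stays in one box. Let $(i,j)\in\{0,\dots,m-1\}^2$ be its position in the box. Every edge of $H$ increases $i+j$, so directed walks have at most $2m$ edges. For each position $(i_0,j_0)$, consider the two subgraphs of $H$ induced by the conditions
\[
\max\{i-i_0,\,j-j_0\}=0\qquad\text{and}\qquad\min\{i-i_0,\,j-j_0\}=0.
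\]
They are convex, because $i$ and $j$ never decrease along edges. They are also diamond-free. Otherwise one of them contains two internally disjoint directed paths from a node $u$ to a node $v$. Undoing the contraction gives a cycle that avoids $A_1\cup A_2$, and so is flat for neither potential. Then both $i$ and $j$ are larger at $v$ than at $u$, which is impossible. We apply Lemma~\ref{lem:links} to these $2m^2$ subgraphs, and let $A^*$ be the union of the resulting sets.

Let $\gamma$ be a cycle of inner edges that is flat for $\phi$. It is flat for both $\eta$ and $\phi_2+h(\psi)$, so it stays in one box. The values of $\psi$ on this box form an interval of length $2m-2$. If $h$ has slope $1$ on this interval, then $\gamma$ is flat for $\phi_1$ and has no edge of type 2, so it meets $A$. The case of slope $0$ is symmetric.

Otherwise the slope changes exactly once in the interval, at some point $t$, and all edges of $\gamma$ are critical. Up to a constant, $\phi_2+h(\psi)$ equals $\max\{\phi_1-t,\phi_2\}$ or $\min\{\phi_1-t,\phi_2\}$ on the box. A level set of this function either lies in one row or column of the box, or is described by one of the conditions above. In the first case, $\gamma$ is flat for $\phi_1$ or $\phi_2$, and meets $A_1\cup A_2$. In the second case, either $\gamma$ meets $A_1\cup A_2$, or its edges in $S$ contain a cycle of one of our subgraphs and it meets $A^*$.
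\end{proof}

We also need one patched potential that is close to $\lambda\pi$ everywhere. It will be used only on a small random part of the graph, so it may be expensive.

\begin{lemma}\label{lem:background}
For some $\theta$, the potential $\phi_0=\lfloor\lambda\pi+\theta\rfloor$ extends to a patched potential $\Phi_0$ of cost $O(\eps^{-7})\,c(x)$.
\end{lemma}

\begin{proof}
Choose $\theta$ with $c\cdot\nabla\phi_0\le\lambda c(x)$. On each cell choose an outcome $\sigma$ of Lemma~\ref{lem:reference}, so that altogether $c\cdot\nabla\sigma\le\beta c(x)$. Let $Y=\partial\phi_0+(2\|\phi_0\|+1)Z$, which costs $O(c(x))$. It vanishes exactly on the inner edges that are flat for $\phi_0$. Let $F$ consist of those that are also flat for $\sigma$, let $S$ be the rest, and let $A=\emptyset$. Then $F$ is a forest and $c(S)\le\beta c(x)$.

On each component of the resulting digraph $H$, any two values of $\lambda\pi$ differ by less than $1$. Since $\sigma$ increases along every edge of $H$, property (1) of Lemma~\ref{lem:reference} shows that directed walks have $O(1/\eps)$ edges. Since $\lambda(1-\eps)\ge1$, property (2) shows that $H$ is diamond-free. Now apply Lemma~\ref{lem:links} with $Q=H$.
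\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Apply Lemma~\ref{lem:local} to the ball of every cell, and stop if it returns an inequality. Otherwise, restrict each random potential to its cell. We use a single uniform random number to select the outcomes in all cells. This gives a random patched potential $(\phi,\emptyset)$ with polynomially many outcomes, with $\|\phi\|\le B$ and $\E\phi=\lambda\pi$. Its expected cost is $\lambda c_{\rm in}$, where $c_{\rm in}$ is the cost of $x$ on the inner edges.

\emph{Averaging.} Let $k=\lceil14\log_2(1/\eps)\rceil$. Draw $2^k$ independent samples, and splice them in pairs for $k$ rounds. Each splice uses a fresh function $h$ with $h(0)=0$, whose slope alternates between $0$ and $1$ on intervals of length $M$, with a uniformly random phase. Then $\E h(t)=t/2$ and $|h(t)-t/2|\le M$. An edge has each type with probability at most $1/2$, and is critical with probability $O(m/M)=O(m^{-9})$. By \eqref{eq:eta} and Lemma~\ref{lem:splice}, the splice of $\Phi_1$ and $\Phi_2$ has expected cost at most
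\[
\Bigl(\frac12+O\Bigl(\frac1m\Bigr)\Bigr)\bigl(\cost(\Phi_1)+\cost(\Phi_2)\bigr)+O\Bigl(\frac{c(x)}{m\eps^2}\Bigr).
\]
Its potential is within $O(\eps^2K)$ of $(\phi_1+\phi_2)/2$, so all norms stay below $2B$. The final result $\Phi'=(\phi',A')$ therefore satisfies
\[
\E\cost(\Phi')\le\lambda c_{\rm in}+O(\eps)\,c(x),
\]
and $\phi'$ is always within $O(\eps K)$ of the average of the samples.

By Chebyshev's inequality, at any given node this average differs from $\lambda\pi$ by more than $\eps K$ with probability at most $B^2/(2^k\eps^2K^2)=O(\eps^8)$. So there is an integer $M_1=\Theta(\eps K)$, with $M_1\ge M$, such that every node $a$ satisfies
\[
\Pr\bigl[\,|\phi'(a)-\phi_0(a)|>M_1\bigr]=O(\eps^8).
\]

\emph{Removing the exceptions.} Splice $\Phi_1=\Phi'$ with $\Phi_2=\Phi_0$, using $h(z)=\max\{-t,\min\{z,t\}\}$ for a uniform integer $t\in(2M_1,3M_1]$. The result $\Phi=(\phi,A)$ always satisfies
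\begin{equation}\label{eq:close}
\|\phi-\lambda\pi\|\le1+3M_1+\|\eta\|=O(\eps K).
\end{equation}
Again, an edge is critical with probability $O(m^{-9})$. We always have $\nabla\phi\le\nabla\phi'+\nabla\phi_0+\nabla\eta$. If $|\phi'-\phi_0|\le M_1$ at both ends of an edge, then the edge has type 1 and the term $\nabla\phi_0$ is absent. Consequently
\begin{align*}
\E\cost(\Phi)&\le\E\cost(\Phi')+O(\eps^8)\cost(\Phi_0)+O(1/m)\bigl(\E\cost(\Phi')+\cost(\Phi_0)+c(x)/\eps^2\bigr)\\
&\le\lambda c_{\rm in}+O(\eps)\,c(x).
\end{align*}

\emph{Gluing.} Consider the circulation
\[
y=\lambda x+\partial(\phi-\lambda\pi)+\bigl(2\|\phi-\lambda\pi\|+1\bigr)Z.
\]
It equals $\nabla\phi$ on inner edges. On the other edges it is at least $1$, and by \eqref{eq:close} at most $\lambda x+O(\eps K)Z$. By integrality of minimum-cost flows, there is an integer circulation, no more expensive than $y$, that equals $\nabla\phi$ on inner edges and is at least $1$ elsewhere. Add to it a cheapest closed walk through each arc of $A$. The result vanishes on no dual cycle, so it is a tour. Its expected cost is at most
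\[
\E\cost(\Phi)+\lambda\bigl(c(x)-c_{\rm in}\bigr)+O(\eps K)\,c(Z)\le(1+O(\eps))\,c(x).
\]

The algorithm only has to keep track of the potentials. For the final $\phi$, a cheapest valid $A$ is the complement of a maximum-price spanning forest of the flat inner edges. There are $\mathrm{poly}(1/\eps)$ random choices, each with polynomially many outcomes, so we try them all and return the best tour. The bound $W$ used in Lemma~\ref{lem:dp} is also $\mathrm{poly}(1/\eps)$. Hence the running time is polynomial in the size of the instance and of $x$, with exponent $\mathrm{poly}(1/\eps)$.
\end{proof}

\section{Cutting short handles}\label{sec:handles}

Li~\cite{Li} reduces the asymmetric path problem with a bounded number of paths to ATSP. His reduction calls the ATSP algorithm on subsets of the shortest-path metric, and these need not be graphs of bounded genus. We need a version that calls it only on induced subgraphs. The dynamic program below is his, as is the idea of paying for additional fragments with the cost of the arcs that are cut. We include a full proof, since we must measure distances inside each part.

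\begin{lemma}\label{lem:handles}
Assume Theorem~\ref{thm:main} for Euler genus less than $g$, and fix an integer $r_0$. Suppose that we are given a set $X$ of arcs such that every component of $G_0=G-X$ has Euler genus less than $g$, and a spanning closed walk $Q$ that uses $X$ at most $r_0$ times. Then we can compute in polynomial time a tour whose cost is at most
\[
(1+\eps)c(P)+3\eps\bigl(c(P)+c(Q)\bigr)
\]
for every tour $P$ with $P(X)\le r_0$.
\end{lemma}

\begin{proof}
Regard $P$ and $Q$ as walks that start and end at a fixed vertex. For $U\subseteq V$, a \emph{fragment} is a maximal subwalk of $P$ or $Q$ in $G_0[U]$. Let $w(U)$ be the total cost of the fragments. Let $d(U)\in[0,\infty]$ be the largest directed distance in $G_0[U]$.

\emph{A decomposition.} For the analysis, we split $V$ recursively. Each set $U$ carries an upper bound $r(U)$ on its number of fragments, and a budget $b(U)$. Initially $r(V)=2r_0+2$ and $b(V)=\eps w(V)$. When a set is split, its budget is shared among its children in proportion to $w$, and children with $w=0$ get nothing. A set is a leaf if $r(U)d(U)\le b(U)$. In particular, singletons are leaves. Consider any other set $U$, and write $r,d,w,b$ for its parameters.

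If $d=\infty$, we split $U$ along a cut that $G_0[U]$ crosses in at most one direction. Neither side has more fragments than $U$, and both inherit the bound $r$.

Otherwise, choose a vertex from which some other vertex is at distance $d$ in $G_0[U]$, and let the \emph{height} of a vertex be its distance from the chosen one. For a level $t\in[0,d)$, let $u(t)$ be the number of steps of fragments that go from height at most $t$ to height greater than $t$. A step gains at most its cost in height, so $\int_0^d u(t)\,dt\le w$.

A fragment that leaves a range of heights and later returns must cross a boundary of the range upwards. So the vertices between levels $t$ and $t'$ have at most $r+u(t)+u(t')$ fragments, and those on one side of $t$ have at most $r+u(t)$. If $u(t)=0$ for some $t$, we split at $t$, and both sides inherit $r$.

It remains to treat the case where $u\ge1$ everywhere, which forces $w>0$ and $b>0$. The ratio $w/b$ never increases along a branch, so $w\le b/\eps<rd/\eps$. Hence levels of total measure at least $d/2$ have $u\le2r/\eps$. Therefore, for some power of two $j$, the levels with $j/2<u\le j$ have measure at least $d/(2\log_2(8r/\eps))$. We split at all these levels, and give the children the bound $r+2j$. The steps that join different children cost at least the integral of $u$ over these levels. Since $b<rd$,
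\[
\frac wb-\frac{\sum_{\text{children }U'}w(U')}{b}\ \ge\ \frac{j}{4r\log_2(8r/\eps)}\ \ge\ \frac18\int_r^{r+2j}\frac{dz}{z\log_2(8z/\eps)}.
\]
The left side is the drop in the ratio $w/b$, which starts at $1/\eps$ and stays non-negative. The integral diverges at infinity. So all bounds $r(U)$ are at most a constant $r^*$ that depends only on $r_0$ and $\eps$.

We make the decomposition binary by removing the children one at a time, in order of height. The intermediate sets are ranges of heights, so they also have at most $r^*$ fragments.

\emph{The dynamic program.} A state consists of a set $U$ that is the vertex set of at most $r^*$ subwalks of $Q$, and a non-empty list of at most $r^*$ ordered pairs in $U$. There are polynomially many states. A solution consists of one walk in $G_0[U]$ for each pair, such that the walks together visit all of $U$. For each state we keep the best of the following candidates.
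\begin{itemize}
\item If $G_0[U]$ is strongly connected, take a shortest path for each pair, and insert a $(1+\eps)$-approximate tour of $G_0[U]$ into one of these paths. Such a tour is available by assumption.
\item Take the solutions of two states whose sets partition $U$, and concatenate their walks using arcs between the two sets, in any way that yields the required pairs.
\end{itemize}
We return the cheapest closed walk formed from a stored solution on $V$ and at most $r_0$ arcs of $X$.

The fragments of $P$ define a state for each set of the decomposition. At a leaf $U$, they can be joined into a tour of $G_0[U]$ at extra cost at most $r(U)d(U)\le b(U)$. So the first candidate costs at most $1+\eps$ times their cost, plus $3b(U)$. At the other sets, the program can use the same connecting arcs as $P$. The budgets of the leaves sum to at most $\eps(c(P)+c(Q))$, which gives the stated bound.
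\end{proof}

\section{The algorithm}\label{sec:algorithm}

It remains to run the ellipsoid method, using Theorem~\ref{thm:round} at wide points and Lemma~\ref{lem:handles} at the other feasible points. We also use the algorithm of~\cite{STV}, which finds in polynomial time a tour whose cost is within a constant factor of the Held-Karp optimum.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on the Euler genus. The algorithm of~\cite{STV} settles the case $\OPT=0$. Otherwise it provides $O(1/\eps)$ candidates for a number $\Lambda$ with $\OPT\le\Lambda\le(1+\eps)\OPT$. We try them all, and return the cheapest tour recorded in any run.

For each candidate, we run the central-cut ellipsoid method~\cite{GLS} in the space of circulations. We treat the current center $x$ as follows.
\begin{enumerate}
\item If $x$ violates a constraint of the Held-Karp LP, or the constraint $c(x)\le(1+\eps)\Lambda$, we cut with that constraint.
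\item Otherwise we compute a shortest non-contractible dual cycle, if there is one~\cite{MT}. Suppose that its edge set $X$ has $x(X)\le L$. Cutting the surface along the cycle shows that every component of $G-X$ has smaller Euler genus. We run the algorithm of~\cite{STV} with the costs on $X$ increased by $\Lambda/L$. As $x$ costs $O(\Lambda)$ in this instance, we get a tour $Q$ with $c(Q)=O(\Lambda)$ and $Q(X)=O(L)$. We record the tour given by Lemma~\ref{lem:handles}, with $L\le r_0=O(L)$, and cut with $y(X)\ge L+1$.
\item Otherwise $x$ is wide, and we apply Theorem~\ref{thm:round}. If it returns a tour, we record it and stop. If it returns an inequality, we cut with it.
\end{enumerate}

Consider the run with the correct $\Lambda$, and fix an optimal tour $P$ with multiplicities at most $|V|$. If step 3 records a tour, it costs at most $(1+O(\eps))\OPT$. The same holds for the tour recorded in step 2 whenever $P(X)\le L$. As long as neither event has occurred, every cut is valid for the set
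\[
\{P+y:\ y\text{ is a circulation},\ 0\le y\le1,\ c(y)\le\eps\Lambda\}.
\]
Since $G$ is strongly connected, this set has volume at least $2^{-\mathrm{poly}(n)}$ in the space of circulations. It lies within distance $\mathrm{poly}(n)$ of the origin. So one of the two events occurs within a polynomial number of iterations, after which we stop the run. The number of iterations and the precision of the centers depend only on the dimension and on these two bounds.

Rescaling $\eps$ by a constant gives the ratio $1+\eps$. For planar graphs step 2 never applies. This provides the base of the induction, and gives the running time $n^{\mathrm{poly}(1/\eps)}$.
\end{proof}

\end{document}
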